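\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Var{\mathrm{Var}}
\def\que{\mathrm{que}}
\def\ann{\mathrm{ann}}
\def\eps{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Pinning of a random polymer:\\ a dichotomy for the onset of disorder relevance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a directed polymer interacting with i.i.d.\ charges on an interface, with an excursion length distribution that decays like $n^{-1-\alpha}$, $\alpha\in(0,\frac12)$. The quenched and the annealed critical curve agree up to an inverse temperature $\beta_c$ and separate beyond it. We prove that they can separate in \emph{exactly two ways}. Either $\beta_c$ equals the explicit second moment threshold $\beta_2$, and the gap between the curves is of exact order $(\beta-\beta_c)^{\alpha/(1-2\alpha)}$, or $\beta_c>\beta_2$, and the gap vanishes faster than any power of $\beta-\beta_c$. The result needs no small parameter and has no borderline case. The first alternative holds if and only if, at $\beta_2$, some moment of order larger than $2$ of the partition sum stays bounded. Both alternatives occur, even for one and the same excursion length distribution. This answers a question of Toninelli, and gives $\beta_c$ in closed form for a family of models.

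\medskip\noindent
{\it AMS subject classifications.} 60K37, 82B27, 82B44.
\end{abstract}

\section{Introduction and main results}

\subsection{The model}

{\bf 1.\ Polymer configuration.} The times at which the polymer visits the interface form a renewal process $\tau=\{0=\tau_0<\tau_1<\cdots\}$ with law $P^*$. Its increments have a probability distribution $\rho$ on $\N$ such that
\begin{equation}\label{rho}
c_1n^{-1-\alpha}\le\rho(n)\le c_2n^{-1-\alpha}\quad\forall\,n\in\N,\qquad \alpha\in(0,\tfrac12),\quad 0<c_1\le c_2<\infty.
\end{equation}
(Our $1+\alpha$ is the $\alpha$ of den Hollander and Opoku \cite{dHO}.) We put $u(n)=P^*(n\in\tau)$.

\step{2.\ Disorder.} The charges $\omega=(\omega_i)_{i\in\N}$ are i.i.d.\ with marginal $\mu$ and joint law $\P$. They have mean $0$ and variance $1$, and
\begin{equation}\label{mgf}
M(t)=\log\E(e^{t\omega_1})<\infty\qquad\forall\,t\in\R.
\end{equation}
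Conditions \eqref{rho}--\eqref{mgf} are in force throughout.

\step{3.\ Partition sum.} For inverse temperature $\beta\ge0$ and bias $h\in\R$, let
\begin{equation}
Z_n^{\beta,h}=E^*\Big(\exp\Big[\sum_{i=1}^n(\beta\omega_i-h)1_{\{i\in\tau\}}\Big]1_{\{n\in\tau\}}\Big).
\end{equation}

\step{Key example:} The Sibuya distribution is defined by $\sum_n\rho(n)z^n=1-(1-z)^\alpha$. It satisfies \eqref{rho}. At $\alpha=\frac12$ it becomes the law of half the return time of simple random walk.

\subsection{Quenched and annealed critical curve}

The quenched free energy $g^\que(\beta,h)=\lim_n\frac1n\log Z_n^{\beta,h}$ exists $\omega$-a.s., is non-random and non-negative, and is non-increasing in $h$ (see Giacomin \cite{Gi}). The \emph{quenched critical curve} is $h_c^\que(\beta)=\inf\{h\colon g^\que(\beta,h)=0\}$. Replacing $Z_n^{\beta,h}$ by its mean gives the \emph{annealed critical curve} $h_c^\ann(\beta)=M(\beta)$. Our subject is the gap
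\begin{equation}
\Delta(\beta)=h_c^\ann(\beta)-h_c^\que(\beta)\ge0.
\end{equation}
By Cheliotis and den Hollander \cite[Theorem 1.6]{CdH} (see also \cite{GLT}), there is a $\beta_c\in[0,\infty]$ such that $\Delta(\beta)=0$ for $\beta\le\beta_c$ and $\Delta(\beta)>0$ for $\beta>\beta_c$. In the latter range the disorder is called \emph{relevant}. We have $\beta_c<\infty$ whenever $\mu$ has no atom at the top of its support \cite[Corollary 1.10]{CdH}.

\subsection{Moments on the annealed critical curve}

Put
\begin{equation}
\sigma^2(\beta)=e^{M(2\beta)-2M(\beta)}-1,\qquad\chi=\sum_{n\in\N}u(n)^2<\infty .
\end{equation}
The function $\sigma^2$ has a strictly positive derivative on $(0,\infty)$. The \emph{second moment threshold} $\beta_2>0$ is the solution of $\sigma^2(\beta)\chi=1$, with $\beta_2=\infty$ if there is none. It is known that $\beta_c\ge\beta_2$ \cite[Corollary 1.8]{CdH}.

Abbreviate $Z_n=Z_n^{\beta,M(\beta)}$ and $Z_0=1$. For $p\ge1$ the sequence $\E(Z_n^p)$ is supermultiplicative and at least $u(n)^p$. Hence
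\begin{equation}
\lambda_p(\beta)=\lim_{n\to\infty}\tfrac1n\log\E(Z_n^p)=\sup_{n\in\N}\tfrac1n\log\E(Z_n^p)\ge0 ,
\end{equation}
and $\lambda_p(\beta)=0$ if and only if $\E(Z_n^p)\le1$ for all $n$. Define
\begin{equation}
p^*(\beta)=\sup\{p\ge1\colon\lambda_p(\beta)=0\},\qquad p_\alpha=\frac1{1-\alpha}\in(1,2),\qquad\gamma=1-2\alpha .
\end{equation}
By Jensen's inequality and continuity in $p$, we have $\lambda_p(\beta)=0$ if and only if $p\le p^*(\beta)$.

\subsection{Main results}

The first theorem lists the possible ways in which the two critical curves separate. The symbol $\asymp$ means that the ratio of the two sides is bounded away from $0$ and $\infty$.

\begin{theorem}\label{dich}
Suppose that $\beta_c<\infty$.\\
(I) If $\beta_c=\beta_2$, then $\Delta(\beta_c+v)\asymp v^{\alpha/(1-2\alpha)}$ as $v\downarrow0$.\\
(II) If $\beta_c>\beta_2$, then $\Delta(\beta_c+v)=o(v^k)$ as $v\downarrow0$, for every $k\in\N$.
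\end{theorem}

The second theorem characterizes $\beta_c$, and the two cases, in terms of moments.

\begin{theorem}\label{mom}
(i) For every $\beta\geq 0$: $\Delta(\beta)=0\iff p^*(\beta)>1\iff p^*(\beta)\ge p_\alpha$.\\
(ii) Suppose that $\beta_2<\infty$. Then $\beta_c=\beta_2$ if and only if $p^*(\beta_2)>2$.\\
(iii) If $\beta_2<\beta_c<\infty$, then $p^*(\beta_c)=p_\alpha$.
\end{theorem}

The third theorem shows that neither case is empty.

\begin{theorem}\label{both}
(i) For all $c_1,c_2,\mu$ there is an $\alpha_0<\frac12$ such that $\beta_c=\beta_2<\infty$ whenever \eqref{rho} holds with $\alpha\in(\alpha_0,\frac12)$.\\
(ii) If $\alpha<\frac25$ and $\beta_2<\infty$, then $\beta_c>\beta_2$.\\
(iii) For every $\rho$ there is a two-point law $\mu$ such that $\beta_2<\beta_c<\infty$.
\end{theorem}

\begin{corollary}\label{sib}
Let $\rho$ be the Sibuya distribution with $\alpha\in[0.48,0.5)$, so that $\chi=\Gamma(1-2\alpha)/\Gamma(1-\alpha)^2-1$. Then case (I) holds for Gaussian charges, with $\beta_c^2=\log(1+1/\chi)$, and for symmetric $\pm1$ charges, with $\tanh^2\beta_c=1/\chi$.
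\end{corollary}

\subsection{Discussion}

{\bf 1.} For power-law tails with $\alpha\ge\frac12$ we have $\beta_c=0$, and the gap near $\beta=0$ has been estimated in \cite{DGLT,AZ,GLT,BL}. For instance, $\Delta(\beta)\asymp\beta^{2\alpha/(2\alpha-1)}$ when $\alpha\in(\frac12,1)$. For $\alpha<\frac12$, weak disorder is irrelevant \cite{Al,To2,La1}, and upper and lower bounds on $\beta_c$ are given in \cite{CdH}. Toninelli \cite{To1} asked how smooth the quenched critical curve is at $\beta_c$. Theorem~\ref{dich} gives the order of contact of the two curves for every $\alpha\in(0,\frac12)$. By Corollary~\ref{sib} and Theorem~\ref{both}(iii), this order is not determined by $\rho$ alone.

\step{2.} The exponent in (I) comes from the two-replica correlation length $(\beta-\beta_2)^{-1/\gamma}$. It agrees with what perturbative renormalization around $\alpha=\frac12$ suggests (see Bhattacharjee and Mukherji \cite{BM}). Theorem~\ref{dich} shows that no other finite exponent is possible, however strong the disorder is at $\beta_c$.

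\step{3.} For several closely related models, the analogue of $\beta_c>\beta_2$ has been conjectured in the whole transient regime away from marginality: see Birkner, Greven and den Hollander \cite[Conjecture 1.8]{BGdH}, Alexander and Berger \cite{AB}, and Junk and Lacoin \cite[Section 2.1]{JL2}. Theorem~\ref{both}(i) shows that this picture fails for random pinning. The value $\frac25$ in Theorem~\ref{both}(ii) is not new: it is the condition under which \cite{AB} proves a critical point shift for a renewal pinned on a quenched copy of itself. Here it follows from Theorem~\ref{dich} and a finite-size bound in the spirit of \cite{CCFS}.

\step{4.} The closest earlier results concern the directed polymer in a random environment on $\mathbb Z^d$, $d\ge3$, where $\beta_c>\beta_2$ always. Junk and Lacoin \cite{JL1,JL2} showed that the critical moment exponent equals $1+2/d$, and Lacoin \cite{La2} showed that the free energy vanishes faster than any power at $\beta_c$. Theorems~\ref{mom}(iii) and \ref{dich}(II) are the counterparts of these results. The exponent $p_\alpha$ appears for pinning with heavy-tailed charges in Lacoin and Sohier \cite{LS}.

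\step{5.} We borrow several tools. Building large values of $Z_n$ by concatenation, and then detecting them under the size-biased law, is an idea from \cite{JL1,JL2}. Detection through a proxy of the partition sum is used in \cite{BCT}. Lemma~\ref{loc} is a rare stretch argument \cite{GT}, and Lemma~\ref{deloc} rests on fractional moments and coarse graining \cite{DGLT,GLT,BL}. Lemma~\ref{diff} is modeled on the susceptibility bound in \cite{AN}, and the third moment expansion follows \cite{CSZ}. What makes the dichotomy exhaustive is Lemma~\ref{kernel}, which exploits any moment above $2$, together with Lemma~\ref{susc}, which exploits the absence of such a moment.

\step{6.} For the copolymer with pinning, \cite[Section 1.4]{dHO} shows that the quenched critical curve is infinite precisely when the pinning bias satisfies $\bar h\le h_c^\que(\bar\beta)-\log2$, and likewise for the annealed curve. Thus $\Delta(\bar\beta)$ is the width of the window of biases for which the annealed model is localized at every solvent bias while the quenched model is not. Our theorems describe how this window opens.

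\step{7.} We do not determine the rate at which the gap vanishes in case (II). We also do not decide which case holds in the key example when $\alpha\in[0.4,0.48)$.

\subsection{Outline}

Section~\ref{S2} collects moment estimates. Section~\ref{S3} states two finite-size criteria and derives Theorem~\ref{mom}(i). Section~\ref{S4} proves the dichotomy and the rest of Theorem~\ref{mom}. Section~\ref{S5} proves Theorem~\ref{both} and Corollary~\ref{sib}. Two technical proofs are placed in Appendices~\ref{A}--\ref{B}. Constants $c,C\in(0,\infty)$ may change from line to line, and never depend on lengths or on $v$. Intervals of sites are intervals of integers.

\section{Block partition sums and their moments}\label{S2}

\subsection{Notation and second moments}

Put $\bar\rho(n)=\sum_{k>n}\rho(k)$, $V(n)=\sum_{k=0}^nu(k)$ and $\bar\chi(n)=\sum_{k>n}u(k)^2$. The next lemma is proved in Appendix~\ref{A}.

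\begin{lemma}\label{ren}
(a) If a distribution on $\N$ has tail $\asymp(n+1)^{-s}$ with $s\in(0,1)$, then its expected number of renewals in $[0,n]$ is $\asymp(n+1)^s$.\\
(b) There are $a,b>0$ such that
\begin{equation}\label{ab}
a(n+1)^{\alpha-1}\le u(n)\le b\,n^{\alpha-1}\qquad\forall\,n\in\N.
\end{equation}
For $\alpha\in[\frac14,\frac12)$ they can be chosen to depend on $c_1,c_2$ only.
\end{lemma}

In particular, $V(n)\asymp1/\bar\rho(n)\asymp(n+1)^\alpha$ and $\bar\chi(n)\asymp(n+1)^{-\gamma}$.

Let $\psi_\beta(x)=e^{\beta x-M(\beta)}$, $\eta_i=\psi_\beta(\omega_i)$ and $\xi_i=\eta_i-1$, so that $\xi_i$ has mean $0$ and variance $\sigma^2(\beta)$. For a set $\pi=\{k_0<\cdots<k_r\}$, write
\[
\rho(\pi)=\prod_{i=1}^r\rho(k_i-k_{i-1}),\qquad u(\pi)=\prod_{i=1}^ru(k_i-k_{i-1}),\qquad\eta^\pi=\prod_{k\in\pi}\eta_k,\qquad\xi^\pi=\prod_{k\in\pi}\xi_k .
\]
Let $Z(m,n)$ be $Z_{n-m}$ evaluated in the charges $\omega_{m+1},\dots,\omega_n$. For $m<n$ put $\hat Z(m,n)=Z(m,n)/\eta_n$ and $\hat Z_n=\hat Z(0,n)$. Expanding $\eta_i=1+\xi_i$ gives
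\begin{equation}\label{chaos}
\hat Z(m,n)=\sum_{I\subset(m,n)}u(I\cup\{m,n\})\,\xi^I .
\end{equation}
The \emph{block partition sum}, in which both endpoints are free, is
\begin{equation}\label{Y}
Y_\ell=\ell^{-1-\alpha}\sum_{\emptyset\ne\pi\subset[1,\ell]}\rho(\pi)\eta^\pi
=y_\ell+\ell^{-1-\alpha}\sum_{\emptyset\ne I\subset[1,\ell]}V(\min I-1)\,u(I)\,V(\ell-\max I)\,\xi^I .
\end{equation}
Its mean $y_\ell=\ell^{-1-\alpha}\sum_{k<\ell}V(k)$ lies in a fixed interval $[y_*,y^*]\subset(0,\infty)$. The intervals $((j-1)\ell,j\ell]$, $j\in\N$, are called \emph{blocks}. If $\psi\ge0$ has $\mu$-mean $1$, then $Y_\ell[\psi]$ denotes \eqref{Y} with $\eta_i$ replaced by $\psi(\omega_i)$. For $s>0$ and $n\ge0$, let
\[
U_s(n)=\sum_{I\colon\min I=0,\ \max I=n}s^{|I|}u(I)^2 .
\]

\begin{lemma}\label{var}
Let $\psi\ge0$ have mean $1$ and variance $s>0$.\\
(a) If $D=s^{-1}-\chi+\bar\chi(\ell)>0$, then $\sum_{k\le\ell}U_s(k)\le1/D$ and $\Var(Y_\ell[\psi])\le C\ell^{-\gamma}/D$.\\
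(b) If $s=1/\chi$, then $\Var(Y_\ell[\psi])\ge c$ for $\ell\ge4$.\\
(c) $\lambda_2(\beta)=0$ if and only if $\beta\le\beta_2$.
\end{lemma}

\begin{proof}
Orthogonality in \eqref{Y} gives
\[
\Var(Y_\ell[\psi])=\ell^{-2-2\alpha}\sum_{1\le i\le j\le\ell}V(i-1)^2\,U_s(j-i)\,V(\ell-j)^2 .
\]
For (a), require only that each gap of $I$ is at most $\ell$. This bounds $\sum_{k\le\ell}U_s(k)$ by $s\sum_{r\geq0}[s(\chi-\bar\chi(\ell))]^r=1/D$. Then use $V\le C\ell^\alpha$.

Note that $U_s/s$ is the renewal sequence generated by the weights $su(k)^2$, which have total mass $s\chi$. If $s\chi=1$, then $\sum_{k\le n}U_s(k)\asymp(n+1)^\gamma$ by Lemma~\ref{ren}(a). Restricting to $i\in[\ell/4,\ell/2]$ and $j-i\le\ell/4$, we get (b).

Finally, $\E(\hat Z_n^2)=s^{-2}U_s(n)$ with $s=\sigma^2(\beta)$, by \eqref{chaos}. This is bounded when $s\chi\le1$ and grows exponentially when $s\chi>1$, which is (c).
\end{proof}

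\subsection{Tails}

\begin{lemma}\label{tail}
Fix $\beta$ and $p\ge1$.\\
(a) If $\lambda_p(\beta)=0$, then $\P(\sup_{n\in\N}Z_n\ge t)\le t^{-p}$ for all $t>0$, and $\sup_\ell\E(Y_\ell^p)<\infty$.\\
(b) If $\lambda_p(\beta)>0$, then for all large $t$ there is an $L\le C\log t$ with $\P(Z_L\ge t)\ge t^{-p}$.
\end{lemma}

\begin{proof}
(a) Let $T$ be a stopping time for $\omega$ with $1\le T\le N$. Apply $T$ successively $k$ times, each time to the charges not yet read, and let $T_k$ be the total length. Since $Z_n\ge Z_mZ(m,n)$, the variable $Z_{T_k}$ dominates a product of $k$ independent copies of $Z_T$. Hence
\[
\E(Z_T^p)^k\le\sum_{n=1}^{kN}\E(Z_n^p)\le kN ,
\]
so $\E(Z_T^p)\le1$. Taking for $T$ the minimum of $N$ and the first passage time over a level, we get the first claim.

For the second claim, keep only the paths that visit each of the first $k$ blocks. Their increments between blocks are less than $2\ell$. Therefore $Z_{k\ell+1}$ is at least $c_1\ell^{-1-\alpha}\eta_{k\ell+1}$ times a product of $k$ independent copies of $c_12^{-1-\alpha}Y_\ell$. Letting $k\to\infty$, we find $\E(Y_\ell^p)\le(2^{1+\alpha}/c_1)^p$.

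(b) Choose $\ell$ with $\E(Z_\ell^p)=e^\theta$, $\theta>0$. Under the law with density $Z_\ell^pe^{-\theta}$, the mean $m$ of $\log Z_\ell$ is at least $\theta/p$, because relative entropy is non-negative. Put $\delta=\theta/(4p)$. The law of large numbers under the product of $k$ such laws gives, for large $k$,
\[
\P\big(Z_{k\ell}\ge e^{k(m-\delta)}\big)\ge\tfrac12e^{k\theta-pk(m+\delta)}=\tfrac12e^{k\theta/2}e^{-pk(m-\delta)} .
\]
Take $k=\lceil(\log t)/(m-\delta)\rceil$ and $L=k\ell$.
\end{proof}

\section{Finite-size criteria and proof of Theorem~\ref{mom}(i)}\label{S3}

\subsection{Key lemmas and proof of Theorem~\ref{mom}(i)}

The following two lemmas turn information about one block into bounds on the gap. They hold for all $\beta\ge0$ and $\ell\in\N$, with constants that depend on $\rho$ only. The first is proved in Section~\ref{S3.2}, the second in Appendix~\ref{B}.

\begin{lemma}\label{loc}
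If $K\ge2$ and $\E(Y_\ell;Y_\ell>K)\le\frac12y_*$, then $\Delta(\beta)\le C\ell^{-\alpha}\log K$.
\end{lemma}

\begin{lemma}\label{deloc}
There are $c_*,C_*>0$ with the following property. Let $A$ be an event that depends on $\omega_1,\dots,\omega_\ell$, and put $\kappa=\E(Y_\ell;A)$. If $\kappa>0$ and $\kappa\ge C_*\P(A)^\alpha$, then $\Delta(\beta)\ge c_*\kappa\,\ell^{-\alpha}$.
\end{lemma}

Since $\E(Y_\ell;Y_\ell>K)\le K^{1-p}\E(Y_\ell^p)$, Lemma~\ref{loc} implies that
\begin{equation}\label{locp}
\Delta(\beta)\le C_p\,\ell^{-\alpha}\log\big[2+\E(Y_\ell^p)\big],\qquad p>1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{mom}(i)]
If $p^*(\beta)>1$, then Lemma~\ref{tail}(a) and \eqref{locp} with $\ell\to\infty$ give $\Delta(\beta)=0$.

If $p^*(\beta)<p_\alpha$, pick $p\in(p^*(\beta),p_\alpha)$, and take $t,L$ as in Lemma~\ref{tail}(b). Put $\ell=L+1$ and $A=\{Z(1,\ell)\ge t\}$. Since $Y_\ell\ge\ell^{-1-\alpha}\eta_1Z(1,\ell)$, we have
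\[
\frac{\E(Y_\ell;A)}{\P(A)^\alpha}\ge\ell^{-1-\alpha}\,t\,\P(A)^{1-\alpha}\ge\ell^{-1-\alpha}\,t^{1-p(1-\alpha)} .
\]
The right-hand side tends to infinity with $t$. So Lemma~\ref{deloc} gives $\Delta(\beta)>0$.
\end{proof}

\subsection{Proof of Lemma~\ref{loc}}\label{S3.2}

\begin{proof}
Put $\delta=y_*/4$, and let $Y'$ be the part of the first sum in \eqref{Y} with $|\pi|>\delta\ell^\alpha$. The sets $\pi$ with a given minimum and a given cardinality have total $\rho$-weight at most $1$. Hence $\E(Y_\ell-Y')\le\delta$ and $\E(Y';Y_\ell\le K)\ge y_*/4$. It follows that
\[
r=\P(Y'\ge y_*/8)\ge y_*/(8K).
\]
Call a block good when its copy of $Y'$ is at least $y_*/8$. Let $j_1<j_2<\cdots$ label the good blocks, and put $j_0=0$. The differences $j_i-j_{i-1}$ are i.i.d.\ with mean $1/r$.

Take $h=M(\beta)-\eps$ with $\eps>0$, and $n=j_k\ell+1$. Keep only the paths that, before time $n$, visit precisely the good blocks, each more than $\delta\ell^\alpha$ times. This gives
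\[
Z_n^{\beta,h}\ge c_1\ell^{-1-\alpha}\eta_n\prod_{i=1}^k\Big(c_1\,[2(j_i-j_{i-1})]^{-1-\alpha}\,\tfrac18y_*\,e^{\eps\delta\ell^\alpha}\Big).
\]
By the law of large numbers and Jensen's inequality,
\[
g^\que(\beta,h)\ge\frac r\ell\Big[\eps\delta\ell^\alpha-C-(1+\alpha)\log\frac1r\Big].
\]
This is strictly positive once $\eps\ge C\ell^{-\alpha}\log K$ with $C$ large enough.
\end{proof}

\section{Proof of Theorems~\ref{dich} and \ref{mom}(ii,iii)}\label{S4}

\subsection{Key propositions and proof of the theorems}

\begin{proposition}\label{above}
If $\beta_2<\infty$ and $p^*(\beta_2)>2$, then $\Delta(\beta_2+v)\asymp v^{\alpha/\gamma}$ as $v\downarrow0$.
\end{proposition}

\begin{proposition}\label{below}
Let $\beta_0\in(0,\infty)$ be such that $1<p^*(\beta_0)\le2$.\\
(a) $\Delta(\beta_0+v)=o(v^k)$ as $v\downarrow0$, for every $k\in\N$.\\
(b) If $p^*(\beta_0)>p_\alpha$, then $\beta_0<\beta_c$.
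\end{proposition}

These are proved in Sections~\ref{S4.2} and \ref{S4.3}, respectively.

\begin{proof}[Proof of Theorems~\ref{dich} and \ref{mom}(ii,iii)]
Let $\beta_2<\infty$. By Lemma~\ref{var}(c), $p^*(\beta_2)\ge2$. If $p^*(\beta_2)>2$, then Proposition~\ref{above} gives $\beta_c=\beta_2$ and the estimate in (I). If $p^*(\beta_2)=2$, then Proposition~\ref{below}(b) gives $\beta_c>\beta_2$, because $2>p_\alpha$. This proves Theorems~\ref{mom}(ii) and \ref{dich}(I).

Next, let $\beta_2<\beta_c<\infty$. Then $\Delta(\beta_c)=0$ and $\lambda_2(\beta_c)>0$, so $p_\alpha\le p^*(\beta_c)\le2$ by Theorem~\ref{mom}(i). Apply Proposition~\ref{below} with $\beta_0=\beta_c$. Part (a) is Theorem~\ref{dich}(II), and part (b) forces $p^*(\beta_c)=p_\alpha$.
\end{proof}

\subsection{Proof of Proposition~\ref{above}}\label{S4.2}

We need a reversible way of perturbing the charges that brings the model at $\beta_2+v$ back to the model at $\beta_2$. For Gaussian charges, the Ornstein--Uhlenbeck semigroup does this. The next lemma provides a substitute for general $\mu$.

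\begin{lemma}\label{kernel}
Let $\beta=\beta_2+v$ with $v>0$ small. There is a Markov kernel $Q$ on $\R$, reversible with respect to $\mu$, such that $Q\psi_\beta=\psi_{\beta_2}$ and $\Var_\mu(Q\psi_{\beta_2})\le\chi^{-1}-cv$.
\end{lemma}

\begin{proof}
Put $d=\psi_\beta-\psi_{\beta_2}$. There is an $x_0$ such that $d<0$ on $(-\infty,x_0)$ and $d>0$ on $(x_0,\infty)$. Let $z=\int d^+\,\mathrm d\mu=\int d^-\,\mathrm d\mu>0$. Define
\[
k(x,y)=k(y,x)=\frac{|d(x)|\,d(y)}{z\,[\psi_\beta(y)-\psi_\beta(x)]}\qquad\text{for }x<x_0<y,
\]
and $k=0$ elsewhere. For $x<x_0<y$ we have $\psi_\beta(x)\le\psi_{\beta_2}(x)\le\psi_{\beta_2}(y)\le\psi_\beta(y)$. So the bracket is at least $|d(x)|+d(y)$, and hence $\int k(x,y)\mu(\mathrm dy)\le1$ for every $x\in\R$. Therefore
\[
Qf(x)=f(x)+\int k(x,y)[f(y)-f(x)]\,\mu(\mathrm dy)
\]
is a reversible Markov kernel. Substitution gives $Q\psi_\beta=\psi_\beta-d=\psi_{\beta_2}$.

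Write $\psi=\psi_{\beta_2}$. Then $Q\psi=\psi-Qd$. Since $Q$ is a self-adjoint contraction on $L^2(\mu)$,
\[
\|Q\psi\|^2=\|\psi\|^2-2\langle\psi,d\rangle+2\langle Qd,d\rangle+\|Qd\|^2\le\|\psi\|^2-2\langle\psi,d\rangle+3\|d\|^2 .
\]
We have $\|d\|\le Cv$. Moreover, $\langle\psi,\psi_\beta\rangle=e^{M(\beta+\beta_2)-M(\beta)-M(\beta_2)}$ has a strictly positive derivative at $\beta=\beta_2$, so $\langle\psi,d\rangle\ge cv$. Finally, $Q\psi$ has mean $1$ and $\Var_\mu(\psi)=\chi^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{above}]
Put $\beta=\beta_2+v$.

\step{1.\ Upper bound.} We have $\chi-1/\sigma^2(\beta)\le Cv$. This is at most $\frac12\bar\chi(\ell)$ for $\ell=\lfloor(c/v)^{1/\gamma}\rfloor$ with $c$ small. Then $\E(Y_\ell^2)\le C$ by Lemma~\ref{var}(a), and \eqref{locp} gives $\Delta(\beta)\le Cv^{\alpha/\gamma}$.

\step{2.\ A test statistic.} For $\ell\ge4$, put
\[
Y=Y_\ell[\psi_\beta],\qquad Y^\circ=Y_\ell[\psi_{\beta_2}],\qquad X=Y_\ell[Q\psi_{\beta_2}],
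\]
and let $\mathbf Q=Q^{\otimes\ell}$. Since \eqref{Y} is affine in each weight, $\mathbf QY=Y^\circ$ and $\mathbf QY^\circ=X$. Pick $q>2$ with $\lambda_q(\beta_2)=0$. By reversibility, Jensen's inequality and Lemmas~\ref{var}(b) and \ref{tail}(a), there are constants $c_0,C_0$ such that
\begin{align*}
\E\big(Y(X-y_\ell)\big)&=\Var(Y^\circ)\ge c_0,\\
\E(YX^{q-1})&\le\E\big(Y\,\mathbf Q[(Y^\circ)^{q-1}]\big)=\E\big((Y^\circ)^q\big)\le C_0 .
\end{align*}
On the other hand, $\E(X)=y_\ell$, and Lemmas~\ref{kernel} and \ref{var}(a) give $\Var(X)\le C/(v\ell^\gamma)$.

\step{3.\ Lower bound.} Let $A=\{X-y_\ell>c_0/(2y^*)\}$. H\"older's inequality gives
\[
\tfrac12c_0\le\E(YX;A)\le C_0^{1/(q-1)}\,\E(Y;A)^{(q-2)/(q-1)} .
\]
So $\E(Y;A)\ge\kappa_0$ for a constant $\kappa_0>0$, while $\P(A)\le C/(v\ell^\gamma)$ by Chebyshev's inequality. Take $\ell=\lceil(D/v)^{1/\gamma}\rceil$ with $D$ a large constant. Then Lemma~\ref{deloc} applies and yields $\Delta(\beta)\ge cv^{\alpha/\gamma}$.
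\end{proof}

\subsection{Proof of Proposition~\ref{below}}\label{S4.3}

The proof uses three lemmas about the \emph{susceptibility}
\[
S_N(p,\beta)=\sum_{n=0}^N\E(Z_n^p).
\]
The first says that $S_N$ grows slowly when $p$ is just below $p^*$.

\begin{lemma}\label{susc}
Let $r=p^*(\beta)\in(1,\infty)$ and $0<3\delta<r-1$. Then $S_N(r-3\delta,\beta)\le CN^{7\delta}$ for all $N\in\N$.
\end{lemma}

\begin{proof}
We have $\lambda_r(\beta)=0<\lambda_{r+\delta}(\beta)$. Fix $s\ge1/N$, and put $t=t_0N^3s$ with $t_0\ge1$ a large constant. By Lemma~\ref{tail}, there is an $L\le C\log t$ such that $w=\P(Z_L\ge t)$ satisfies $t^{-r-\delta}\le w\le t^{-r}$. Consider the events
\[
E_n=\{Z_n\ge s,\ Z(n,n+L)\ge t\},
\]
where $n\in[0,N]$ runs through one residue class $\mathcal N$ modulo $L$. By independence, $\P(E_n)=w\,\P(Z_n\ge s)$, and $\P(E_n\cap E_{n'})\le w^2$ for $n\ne n'$. On $E_n$ we have $Z_{n+L}\ge st$. Hence Bonferroni's inequality and Lemma~\ref{tail}(a) give
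\[
w\sum_{n\in\mathcal N}\P(Z_n\ge s)-N^2w^2\le(st)^{-r}.
\]
It follows that $\sum_{n\in\mathcal N}\P(Z_n\ge s)\le s^{-r}t^\delta+N^2t^{-r}\le2s^{-r}t^\delta$. Summing over the $L\le Ct^\delta$ classes, we obtain
\[
\sum_{n=0}^N\P(Z_n\ge s)\le CN^{6\delta}s^{2\delta-r},\qquad s\ge1/N .
\]
Consequently, with $p=r-3\delta>1$,
\[
S_N(p,\beta)\le(N+1)N^{-p}+CN^{6\delta}\int_{1/N}^\infty s^{-1-\delta}\,\mathrm ds\le CN^{7\delta}.\qedhere
\]
\end{proof}

The second lemma allows us to increase $\beta$. The restriction $p\le2$ is essential here.

\begin{lemma}\label{diff}
Let $p\in(1,2]$ and $\beta_0>0$. There is a $C$ such that, for all $N\in\N$ and $v\in[0,1]$,
\[
S_N(p,\beta_0+v)^{-1}\ge S_N(p,\beta_0)^{-1}-Cv .
\]
\end{lemma}

\begin{proof}
For $1\le x\le n$, write $Z_n=A_x+B_x\eta_x$ with $B_x=\hat Z_xZ(x,n)$. Here $A_x,B_x\ge0$ are independent of $\omega_x$. The derivative $\eta_x'=\eta_x[\omega_x-M'(\beta)]$ has mean zero. Hence
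\[
\partial_\beta\E(Z_n^p)=p\sum_{x=1}^n\E\Big(\big[(A_x+B_x\eta_x)^{p-1}-(A_x+B_x)^{p-1}\big]B_x\eta_x'\Big),
\]
where \eqref{mgf} justifies the differentiation. Since $p-1\le1$, the square bracket is at most $(B_x|\xi_x|)^{p-1}$ in absolute value. Also $\E(B_x^p)\le\E(Z_x^p)\E(Z_{n-x}^p)$, because $\E(\eta_x^p)\ge1$. Summing over $n\le N$, we get $\partial_\beta S_N\le CS_N^2$ on $[\beta_0,\beta_0+1]$. Integration gives the claim.
\end{proof}

The third lemma will upgrade slow growth to boundedness when $p>p_\alpha$.

\begin{lemma}\label{conv}
Let $p\in(1,2]$. Put $d_0=1$ and $d_x=\E(|\xi_1|^p)\E(\hat Z_x^p)$ for $x\in\N$. Then, for $0\le m<n$,
\begin{equation}\label{convin}
\E(\hat Z_n^p)\le4\sum_{0\le x\le m<y\le n}d_x\,u(y-x)^p\,d_{n-y}.
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{chaos}, let $x\le m<y$ be the two consecutive elements of $I\cup\{0,n\}$ around $m$. Then
\[
\hat Z_n=\sum_{0\le x\le m<y\le n}D_x\,u(y-x)\,D_y',
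\]
where $D_0=D_n'=1$, and otherwise $D_x=\xi_x\hat Z_x$ and $D_y'=\xi_y\hat Z(y,n)$. The $D_x$, $1\le x\le m$, are martingale differences. So are the $D'_y$, $m<y<n$, in reversed order, and the two families are independent.

The von Bahr--Esseen inequality \cite{vBE} states that $\E|\sum_{k\geq 0}X_k|^p\le2\sum_{k\ge0}\E|X_k|^p$ when $X_0$ is constant, $X_1,X_2,\dots$ are martingale differences and $p\in[1,2]$. Apply it to the first family, conditionally on the second, and then to the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{below}]
Put $p=p^*(\beta_0)-3\delta\in(1,2)$ with $\delta>0$ small.

(a) Take $N=\lfloor(c/v)^{1/(7\delta)}\rfloor$ with $c$ small. Lemmas~\ref{susc}--\ref{diff} give $S_N(p,\beta_0+v)\le CN^{7\delta}$. Since $Y_N\le\sum_{1\le i\le j\le N}\eta_iZ(i,j)$, it follows that $\E(Y_N^p)\le N^C$ at $\beta_0+v$. By \eqref{locp},
\[
\Delta(\beta_0+v)\le CN^{-\alpha}\log N\le Cv^{\alpha/(8\delta)} .
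\]
As $\delta$ is arbitrarily small, the claim follows.

(b) Choose $\delta$ such that $p(1-\alpha)-1>14\delta$, and work at $\beta_0$. Average \eqref{convin} over $m\in[0,n)$, noting that a pair $(x,y)$ occurs for $y-x$ values of $m$. Then sum over $n\in(N,2N]$. Using \eqref{ab} and Lemma~\ref{susc}, we obtain
\[
\sum_{N<n\le2N}\E(Z_n^p)\le\frac CN\,S_{2N}(p,\beta_0)^2\sum_{k\le2N}k\,u(k)^p\le CN^{14\delta+1-p(1-\alpha)} .
\]
Summing over dyadic $N$ gives $\sup_NS_N(p,\beta_0)<\infty$. By Lemma~\ref{diff}, the same holds at $\beta_0+v$ for small $v>0$. Hence $\lambda_p(\beta_0+v)=0$, and $\Delta(\beta_0+v)=0$ by Theorem~\ref{mom}(i).
\end{proof}

\section{Proofs of Theorem~\ref{both} and Corollary~\ref{sib}}\label{S5}

\subsection{Key lemma and proof of Theorem~\ref{both}(i) and Corollary~\ref{sib}}

\begin{lemma}\label{third}
Let $\beta=\beta_2<\infty$ and $m_3=|\E(\xi_1^3)|$. If $a,b$ satisfy \eqref{ab} and
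\begin{equation}\label{Lam}
\Lambda=\frac{8b^2(1-\alpha)\gamma}{a^2\alpha^2}+\frac{15}2\,b^3m_3<1,
\end{equation}
then $\lambda_3(\beta_2)=0$.
\end{lemma}

By Theorem~\ref{mom}(ii), condition \eqref{Lam} implies $\beta_c=\beta_2$. Note also that \eqref{ab} gives
\begin{equation}\label{chibar}
\bar\chi(n)\ge a^2\gamma^{-1}(n+2)^{-\gamma},\qquad n\ge0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{both}(i)]
As $\alpha\uparrow\frac12$, we have $\gamma\downarrow0$, while $a,b$ can be kept fixed by Lemma~\ref{ren}(b). By \eqref{chibar}, $\chi\to\infty$ uniformly in $\rho$. Hence $\beta_2\to0$, $m_3\to0$ and $\Lambda\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sib}]
Here $u(n)=\Gamma(n+\alpha)/[\Gamma(\alpha)\,n!]$, and the formula for $\chi$ is Gauss's hypergeometric sum. The inequality $\Gamma(x+s)\le x^s\Gamma(x)$, $s\in[0,1]$, shows that \eqref{ab} holds with $a=b=1/\Gamma(\alpha)\in[0.48,0.565]$.

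The first term in \eqref{Lam} is therefore at most $0.73$, and \eqref{chibar} gives $\sigma^2(\beta_2)=1/\chi<0.2$. For Gaussian charges, $\sigma^2=e^{\beta^2}-1$ and $m_3=3\sigma^4+\sigma^6<0.13$, so the second term is below $0.18$. For symmetric $\pm1$ charges, $\xi_i=\omega_i\tanh\beta$ and $m_3=0$.
\end{proof}

\subsection{Proof of Lemma~\ref{third}}

\begin{proof}
Write $U=U_{1/\chi}$. We expand the third moment and then bound the resulting transfer operator.

\step{1.} Insert three copies of \eqref{chaos} into $\E(\hat Z_n^3)$. A triple $(I_1,I_2,I_3)$ contributes only if each site of the union lies in two or three of the sets. Label each site by the replicas that contain it. Group the sites into \emph{stretches}: a stretch is either a maximal run of successive sites with the same pair label, or a single site with the triple label. The endpoints $0$ and $n$ act as additional sites with the triple label and weight $1$.

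Suppose there are $m\geq0$ stretches, with spans $y_1,\dots,y_m\ge0$, and let $x_1,\dots,x_{m+1}\ge1$ be the gaps before, between and after them. Each gap $x_i$ carries one factor $u(x_i)$ for every replica present on both of its sides. The number of such replicas is $1$ plus the number of sides with the triple label.

Summing over the interior of a pair stretch $j$ gives $U(y_j)$. The replica that is absent from this stretch is present on both sides of it, and contributes $u(x_j+y_j+x_{j+1})$. A pair stretch has $2$ possible labels when it follows a pair stretch, and $3$ otherwise. Therefore, with
\[
G(x,x')=2\sum_{y\ge0}U(y)\,u(x+y+x')+\tfrac32\,m_3\,u(x)u(x'),
\]
we obtain
\begin{equation}\label{exp3}
\sum_{n\in\N}\E(\hat Z_n^3)\le\frac32\sum_{m\ge0}\ \sum_{x_1,\dots,x_{m+1}\in\N}u(x_1)^2\Big[\prod_{j=1}^mG(x_j,x_{j+1})\,u(x_{j+1})\Big]u(x_{m+1}).
\end{equation}

\step{2.} By Lemma~\ref{var}(a) and \eqref{chibar}, $\sum_{y\le t}U(y)\le\gamma a^{-2}(t+2)^\gamma$ for $t\ge0$. Hence, for $x\ge2$, integration by parts gives
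\[
\sum_{y\ge0}U(y)\,u(x+y)\le\frac{b\gamma(1-\alpha)}{a^2}\int_0^\infty(x+t)^{\gamma+\alpha-2}\,\mathrm dt=\frac{b\gamma(1-\alpha)}{a^2\alpha}\,x^{-\alpha}.
\]
Put $\phi(x)=x^{-\alpha/2}$. Then $u\le b\phi$ on $\N$, and $\sum_{x\in\N}u(x)^2\phi(x)\le b^2\sum_{x\in\N}x^{-5/4}\le5b^2$. Moreover, splitting the integral at $t=x$,
\[
\sum_{x'\in\N}(x+x')^{-\alpha}u(x')\phi(x')\le b\int_0^\infty(x+t)^{-\alpha}t^{\alpha/2-1}\,\mathrm dt\le\frac{4b}\alpha\,\phi(x).
\]
Together these bounds give $\sum_{x'}G(x,x')u(x')\phi(x')\le\Lambda\phi(x)$ for all $x\in\N$. Thus \eqref{exp3} is at most $\frac{15}2b^3\sum_{m\ge0}\Lambda^m<\infty$, and $\lambda_3(\beta_2)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{both}(ii,iii)}

\begin{proof}
(ii) We have $\partial_\beta\eta^\pi=\eta^\pi\sum_{k\in\pi}[\omega_k-M'(\beta)]$. Under the law with density $\eta^\pi$, the summands are independent and centered, with variance $M''(\beta)$. Hence $\E|\partial_\beta\eta^\pi|\le[M''(\beta)|\pi|]^{1/2}$. Furthermore,
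\[
\ell^{-1-\alpha}\sum_{\pi\subset[1,\ell]}\rho(\pi)|\pi|=\ell^{-1-\alpha}\sum_{k=1}^\ell V(k-1)V(\ell-k)\le C\ell^\alpha .
\]
Put $Y=Y_\ell[\psi_{\beta_2+v}]$ and $Y^\circ=Y_\ell[\psi_{\beta_2}]$. The Cauchy--Schwarz inequality yields $\E|Y-Y^\circ|\le Cv\ell^{\alpha/2}$. This is at most $\frac14y_*$ for $\ell=\lfloor(c/v)^{2/\alpha}\rfloor$ with $c$ small. Since $\E((Y^\circ)^2)\le C$ by Lemma~\ref{var}(a), and $\P(Y>K)\le y^*/K$, we get
\[
\E(Y;Y>K)\le\tfrac14y_*+CK^{-1/2}.
\]
Lemma~\ref{loc}, with a large constant $K$, now gives $\Delta(\beta_2+v)\le Cv^2$. If $\beta_c=\beta_2$, then Theorem~\ref{dich}(I) forces $\alpha/\gamma\ge2$, i.e., $\alpha\ge\frac25$.

(iii) Let $\mu$ be the two-point law with mean $0$ and variance $1$ that has mass $\eps$ on its positive value. Then $\xi_1=x(\eps^{-1}1_{\{\omega_1>0\}}-1)$, where $x=x(\beta)$ increases from $0$ to $1$, and $\sigma^2=x^2(1-\eps)/\eps$. For small $\eps$ we thus have $\beta_2<\infty$ and $x(\beta_2)^2\le2\eps/\chi$.

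Fix $p\in(p_\alpha,2)$, so that $\chi_p=\sum_{n\in\N}u(n)^p<\infty$. At $\beta_2$ we have $\E(|\xi_1|^p)\le C\eps^{1-p/2}$. Hence, for small $\eps$, the inequality $4\chi_p\E(|\xi_1|^p)<1$ holds at $\beta_2$, and so also at some $\beta>\beta_2$. Summing \eqref{convin} with $m=n-1$ over $n\le N$ shows that $\sum_n\E(\hat Z_n^p)<\infty$ at this $\beta$. By Theorem~\ref{mom}(i), $\beta_c>\beta_2$.

Finally, $\E(Z_1^{p_\alpha})\to\rho(1)^{p_\alpha}\eps^{1-p_\alpha}$ as $\beta\to\infty$, and this limit exceeds $1$ for small $\eps$. So $p^*(\beta)<p_\alpha$ for large $\beta$, and $\beta_c<\infty$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{ren}}\label{A}

For regularly varying $\rho$, the asymptotics of $u$ is due to Doney \cite{Do}. We include a proof because we need uniform constants.

\begin{proof}
(a) Let $T_k$ be the $k$-th renewal time. Then $P(T_k\le n)\le P(T_1\le n)^k$, and
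\[
P(T_k>n)\le\frac{k\,E(T_1\wedge(n+1))}{n+1}\le Ck(n+1)^{-s}.
\]
Summing $P(T_k\le n)$ over $k\ge0$ gives both bounds.

(b) By (a), $V(n)\asymp(n+1)^\alpha$. Differentiating $\sum_nu(n)z^n=[1-\sum_n\rho(n)z^n]^{-1}$, we get
\begin{equation}\label{nu}
n\,u(n)=\sum_{j=1}^nj\rho(j)\,(u*u)(n-j).
\end{equation}
The right-hand side is at least $c_1n^{-\alpha}V(\lfloor(n-1)/2\rfloor)^2\ge cn^\alpha$, which gives the lower bound.

For the upper bound, fix $\delta\le\frac12$. The terms with $j>\delta n$ contribute at most $c_2(\delta n)^{-\alpha}V(n)^2$ to \eqref{nu}. For $j\le\delta n$ we have $(u*u)(n-j)\le2V(n)\max_{n/4\le k<n}u(k)$. Hence
\[
u(n)\le C\delta^{-\alpha}n^{\alpha-1}+C\delta^{1-\alpha}\max_{n/4\le k<n}u(k),
\]
where the second term is absent for $n=1$. Choose $\delta$ such that $8C\delta^{1-\alpha}\le1$. Induction then gives the claim with $b=2C\delta^{-\alpha}$. All constants depend only on $c_1,c_2$ and on an upper bound for $1/\alpha$.
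\end{proof}

\section{Proof of Lemma~\ref{deloc}}\label{B}

\begin{proof}
Call a block \emph{flagged} when its charges, shifted to $[1,\ell]$, lie in $A$. Note that $\kappa\le y^*$. Fix $\theta\in(\frac1{1+\alpha},1)$, and let $\delta\in(0,\frac14)$ be a small number chosen in Step 5. Constants depend on $\rho$ only, unless they carry the index $\delta$.

\step{1.\ A size-biased path meets a flagged block.} Let $\widetilde\P_x$ be the joint law of a renewal process $\tau$ started at $x$ and of charges that, given $\tau$, are independent, with law $\psi_\beta\mu$ on $\tau$ and law $\mu$ elsewhere. Let $B$ be the block with $\ell<\min B-x\le2\ell$. For $\emptyset\ne\pi\subset B$, require the last renewal before $B$ to lie in $[x,x+\ell]$. This gives
\[
\widetilde\P_x(\tau\cap B=\pi)\ge V(\ell)\,c_1(3\ell)^{-1-\alpha}\,\rho(\pi)\,\bar\rho(\ell)\ge c\,\ell^{-1-\alpha}\rho(\pi).
\]
By \eqref{Y}, $B$ is therefore flagged with probability at least $c\kappa$. If $x'$ is the first renewal after $B$, then
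\[
\widetilde\P_x(x'-x>K\ell)\le V(3\ell)\,\bar\rho((K-3)\ell)\le CK^{-\alpha}\qquad\text{for integers }K\ge4 .
\]
Hence $\widetilde\E_x((x'-x)\wedge m'\ell)\le C(m')^{1-\alpha}\ell$ for $m'\in\N$.

Repeat this trial from $x'$, and so on, $k$ times in total. The same bounds hold for each trial, conditionally on the previous ones. Consequently,
\begin{equation}\label{trial}
\widetilde\P_x\big(\text{no flagged block inside }(x,x+m'\ell]\big)\le(1-c\kappa)^k+Ck(m')^{-\alpha}.
\end{equation}
We can choose $k\le C_\delta/\kappa$, and then $m'\le C_\delta\kappa^{-1/\alpha}$, such that the right-hand side is at most $\delta$. Put
\[
m=\lceil m'/\delta\rceil,\qquad L=m\ell,\qquad w=\bar\rho(L-1)\asymp L^{-\alpha},\qquad\eps=\delta w .
\]
Then $\eps\ge c_\delta\kappa\ell^{-\alpha}$. It remains to show that $g^\que(\beta,h)=0$ for $h=M(\beta)-\eps$.

\step{2.\ Coarse graining.} Let $J_i=((i-1)L,iL]$. A \emph{cluster} is a finite non-empty subset of $\N$ whose gaps are all less than $L$. For $i\le j$, define
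\[
X(i,j)=L^{-1-\alpha}\sum_{\substack{\text{clusters }\pi\\ \min\pi\in J_i,\ \max\pi\in J_j}}\rho(\pi)\,\eta^\pi e^{\eps|\pi|},\qquad X_j=X(1,j).
\]
Cut each path into clusters at its increments of length at least $L$. Such an increment leads from some $J_j$ to some $J_i$ with $i>j$, and its length is at least $(i-j)L/2$. Hence, with $j_0=0$,
\[
\sum_{n\in\N}Z_n^{\beta,h}\le L^{1+\alpha}\sum_{k\in\N}\ \sum_{0<i_1\le j_1<\cdots<i_k\le j_k}\ \prod_{l=1}^kC\,(i_l-j_{l-1})^{-1-\alpha}X(i_l,j_l).
\]
The factors in each product are independent, and $(1+\alpha)\theta>1$. By subadditivity of $x\mapsto x^\theta$, there is a $c_0>0$ such that
\begin{equation}\label{goal}
\sum_{j\in\N}\E(X_j^\theta)\le c_0
\end{equation}
implies $\E([\sum_nZ_n^{\beta,h}]^\theta)<\infty$, and hence $g^\que(\beta,h)=0$.

\step{3.\ First moments.} For a small constant $\nu\in(0,1)$ we have
\[
\sum_{n<L}\rho(n)e^{\nu n/L}\le1-w+C\nu L^{-\alpha}\le1-\tfrac12w .
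\]
A cluster counted in $X_j$ has span at least $(j-2)L$. Since $\eps\le w/4$, it follows that
\begin{equation}\label{decay}
e^{\nu(j-2)}\,\E(X_j)\le L^{-\alpha}\sum_{r\ge0}e^{\eps(r+1)}(1-\tfrac12w)^r\le\frac{4L^{-\alpha}}w\le C .
\end{equation}
Let $X_j^0\le X_j$ be the value of $X_j$ at $\eps=0$. Then
\begin{equation}\label{remove}
\sum_{j\in\N}\E(X_j-X_j^0)=L^{-\alpha}\sum_{r\ge0}(e^{\eps(r+1)}-1)(1-w)^r\le L^{-\alpha}\Big(\frac1{w-\eps}-\frac1w\Big)\le C\delta .
\end{equation}

\step{4.\ Environments without a flagged block.} Let $F$ be the event that no block inside $J_1\cup J_2$ is flagged. Write a cluster with minimum $x$ as an initial piece $\{\tau_0,\dots,\tau_r\}$ of a renewal process started at $x$. Then
\[
\sum_{j\in\N}\E(X_j^0;F)=L^{-1-\alpha}\sum_{x\in J_1}E_x^*\Big(\sum_{r\ge0}1_{\{\{\tau_0,\dots,\tau_r\}\text{ is a cluster}\}}\,\E\big(\eta^{\{\tau_0,\dots,\tau_r\}};F\big)\Big).
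\]
For each $x$, the terms with $\tau_r\le x+m'\ell$ contribute at most $V(m'\ell)\le C\delta^\alpha L^\alpha$ to the outer expectation.

For the other terms, the inner expectation is at most the $\widetilde\P_x$-probability, given $\tau\cap[x,x+m'\ell]$, that no block inside $(x,x+m'\ell]$ is flagged. Given $\tau\cap[x,x+m'\ell]$, the expected number of these terms is at most $1/w$, by the renewal property at the first renewal after $x+m'\ell$. By \eqref{trial}, they contribute at most $\delta/w$.

Combining this with \eqref{decay}--\eqref{remove}, we get
\[
\E(X_j;F)\le C\min\{\delta^\alpha,e^{-\nu j}\}.
\]

\step{5.\ Conclusion.} By assumption, $\P(F^c)\le2m\P(A)\le C_\delta\,C_*^{-1/\alpha}$. This is at most $\delta$ when $C_*$ is large enough, depending on $\delta$. Jensen's and H\"older's inequalities now give
\[
\E(X_j^\theta)\le\E(X_j;F)^\theta+\E(X_j)^\theta\,\P(F^c)^{1-\theta}\le C\min\{\delta^\alpha,e^{-\nu j}\}^\theta+Ce^{-\nu\theta j}\delta^{1-\theta}.
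\]
The sum of the right-hand side over $j$ tends to $0$ as $\delta\downarrow0$. Choose $\delta$ such that \eqref{goal} holds, and then choose $C_*$.
\end{proof}

\end{document}
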